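# Spinorial exterior forms and the optimal stable systolic inequality of the quaternionic projective plane

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the optimal stable systolic ratio of the quaternionic projective plane is 14, and that no metric attains it. This settles a problem left open by Bangert, Katz, Shnider and Weinberger, who placed the ratio in the interval $[6,14]$. Nearly optimal metrics are built from the square of a chiral spinor in eight dimensions. The construction rests on a general theorem, which computes by linear algebra the least volume compatible with comass bounds on rational cohomology classes of degree at least two. We also obtain the optimal constants for $S^4\times S^4$ and $S^3\times S^4$, and determine the ratio of every closed oriented eight-manifold up to a factor smaller than $1.783$.

## 1. Introduction

The subject of this article is the best constant in Gromov's stable systolic inequality. Let $(M,g)$ be a closed, connected and oriented Riemannian manifold of dimension $n$. The *comass* $\|\phi\|$ of a $k$-covector is its maximum on orthonormal $k$-frames. For $x\in H^k(M,\mathbb R)$ and $v\in H_k(M,\mathbb R)$ we set:

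$$\|x\|_g=\inf_{\omega\in x}\ \max_M\|\omega\|\,,\qquad \|v\|_g=\sup\{x(v)\ :\ \|x\|_g\le1\}\,.$$

By a theorem of Federer [11], $\|v\|_g$ is the *stable norm*, namely the infimum of the volumes of real cycles representing $v$. The *stable $k$-systole* $\mathrm{stsys}_k(g)$ is the least stable norm of a non-torsion integral class. The *optimal stable systolic ratio* is:

$$\mathrm{SR}_k(M)=\sup_g\frac{\mathrm{stsys}_k(g)^{n/k}}{\mathrm{vol}(g)}\,.$$

Our main purpose is to find the best constant $C=\mathrm{SR}_4(\mathbb{HP}^2)$ in the inequality:

$$\mathrm{stsys}_4(g)^2\le C\,\mathrm{vol}(g)\qquad\text{on }\mathbb{HP}^2\,.\tag{1.1}$$

Three features distinguish this problem.

- It is the first quaternionic analogue of Gromov's inequality $\mathrm{stsys}_2^m\le m!\,\mathrm{vol}$ on $\mathbb{CP}^m$, which is an equality for the Fubini–Study metric [14].
- The symmetric metric, whose ratio is $10/3$, is not optimal [3]. There is therefore no evident candidate for an extremal metric.
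- The known upper bound is an equality only in the presence of a parallel spinor, and $\mathbb{HP}^2$ carries none.

### 1.1. Stable systoles and Wirtinger inequalities

Upper bounds for stable systoles come from integrating pointwise inequalities for wedge products, called Wirtinger inequalities [2, 13, 14]. Bangert, Katz, Shnider and Weinberger [3] proved that the sharp Wirtinger constant for four-forms on $\mathbb R^8$ is 14. They also proved that $\mathrm{SR}_4(\mathbb{HP}^2)=\mathrm{SR}_4(\mathbb{CP}^4)$, and concluded that:

$$6\le \mathrm{SR}_4(\mathbb{HP}^2)\le14\,.$$

The lower bound comes from the Fubini–Study metric on $\mathbb{CP}^4$. They observed that the value would be 14 if there were a compact manifold with holonomy $\mathrm{Spin}(7)$ and $b_4=1$. To the best of our knowledge no such manifold is known, and neither bound has been improved.

Brunnbauer [4] showed that $\mathrm{SR}_k(M)$ depends only on the multilinear intersection form in degree $k$. Both [3] and [4] pull metrics back by maps to complexes obtained by attaching cells of low dimension, a technique that goes back to Babenko [1]. These are the works closest to ours, and we use the same technique. What we add is a comparison of $M$ with flat tori, in which we retain a few constant forms and discard the remaining cohomology of the tori.

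### 1.2. Squares of spinors as local models

In the theory of spinorial exterior forms [6, 21], a spinor is replaced by its square in the Kähler–Atiyah algebra. A spinorial problem then separates into an algebraic equation, which characterizes the squares, and a differential system for them. In eight Euclidean dimensions the algebraic equation singles out the Cayley forms [21, Chapter 2], and the differential system for a parallel spinor amounts to closedness of the Cayley form.

We use this description of Cayley forms in Section 2, and a similar separation appears in (1.1). The algebraic equation describes the pointwise extremals. We show that it can be solved by a *closed* form on almost all of the volume of $M$, although it cannot be solved by a closed form everywhere. The topology of $M$ is absorbed by a region of negligible volume.

### 1.3. Main results

- In Section 2 we expand self-dual four-forms in squares of chiral spinors, and prove the Wirtinger inequality with a remainder term. The comass of self-dual four-forms was studied in [8], the constant 14 is from [3], and a proof by triality appears in [17]. The use of spinor squares as calibrations is due to Dadok and Harvey [7].
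- In Section 3 we prove the realization theorem, Theorem 3.6. It states that pointwise Wirtinger inequalities are the only obstructions to making the volume small under comass bounds.
- In Section 4 we combine the two to obtain optimal systolic constants.

| Result | Description |
|---|---|
| Theorem 3.6 | The least volume under comass bounds is an explicit norm of the vector of cup products. |
| Theorem 4.2 | Every closed oriented eight-manifold with $b_4=1$ has $\mathrm{SR}_4=14$. |
| Corollary 4.3 | $\mathrm{SR}_4(\mathbb{HP}^2)=14$, and the supremum is not attained. |
| Theorem 4.5 | For any $b_4\geq 1$, the intersection lattice determines $\mathrm{SR}_4$ explicitly up to Grothendieck's constant. |
| Corollaries 4.6 and 4.7 | The optimal constants of $S^4\times S^4$ and $S^3\times S^4$ are 14 and 7. |

## 2. Spinorial exterior forms and comass

This section is purely algebraic. We recall the square of a chiral spinor in eight dimensions and use it to describe the comass of self-dual four-forms.

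### 2.1. Squares of chiral spinors

Let $V=\mathbb R^8$, with volume form $\nu$ and Euclidean norm $|\cdot|$ on forms. The geometric product on $\wedge V^*$ is the associative product determined by $\theta\diamond\alpha=\theta\wedge\alpha+\iota_{\theta^\sharp}\alpha$ for $\theta\in V^*$. We use the following facts from [21, Chapter 2].

There is an isomorphism of algebras $\gamma\colon(\wedge V^*,\diamond)\to\mathrm{End}(\Sigma)$, where $\Sigma$ is a Euclidean space of dimension 16. Four-forms act by symmetric endomorphisms. For every polyform $\alpha$ and all four-forms $\phi,\psi$ we have:

$$\mathrm{Tr}\,\gamma(\alpha)=16\,\alpha^{(0)}\,,\qquad \phi\diamond\nu=\ast\phi\,,\qquad(\phi\diamond\psi)^{(0)}=\langle\phi,\psi\rangle\,.\tag{2.1}$$

The involution $\gamma(\nu)$ splits $\Sigma=\Sigma^+\oplus\Sigma^-$ into orthogonal eight-dimensional eigenspaces, which even forms preserve. For a four-form $\phi$ we write $A_\phi=\gamma(\phi)|_{\Sigma^+}$.

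**Lemma 2.1.** *Every $A_\phi$ is symmetric and traceless. The map $\phi\mapsto A_\phi$ is an isomorphism from $\wedge^4_+V^*$ onto the traceless symmetric endomorphisms of $\Sigma^+$. If $\phi$ is self-dual and $\psi$ is any four-form, then $\mathrm{Tr}(A_\phi A_\psi)=16\langle\phi,\psi\rangle$.*

*Proof.* By (2.1) we have $2\,\mathrm{Tr}A_\phi=\mathrm{Tr}\,\gamma(\phi+\ast\phi)=0$. If $\phi$ is self-dual, then $\phi\diamond\nu=\phi$, so $\gamma(\phi)$ vanishes on $\Sigma^-$. The trace formula now follows from (2.1). It implies injectivity, and both spaces have dimension 35. ∎

**Definition 2.2.** The *square* of a unit spinor $\varepsilon\in\Sigma^+$ is the polyform $\alpha_\varepsilon=\gamma^{-1}(P_\varepsilon)$, where $P_\varepsilon$ is the orthogonal projection onto $\mathbb R\varepsilon$. The *Cayley form* of $\varepsilon$ is the self-dual form $\Phi_\varepsilon$ with $A_{\Phi_\varepsilon}=16P_\varepsilon-2$. We set:

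$$\mathcal Z=\{\pm\Phi_\varepsilon\ :\ \varepsilon\in\Sigma^+,\ |\varepsilon|=1\}\,.$$

Comparing the actions on $\Sigma^+$ and $\Sigma^-$ gives $16\,\alpha_\varepsilon=1+\Phi_\varepsilon+\nu$. Hence the equation $\alpha_\varepsilon\diamond\alpha_\varepsilon=\alpha_\varepsilon$ becomes:

$$\Phi_\varepsilon\diamond\Phi_\varepsilon=14+12\,\Phi_\varepsilon+14\,\nu\,.\tag{2.2}$$

This is the algebraic characterization of metric $\mathrm{Spin}(7)$ forms in [21]. Its components of degree zero and eight are $|\Phi_\varepsilon|^2=14$ and $\Phi_\varepsilon\wedge\Phi_\varepsilon=14\,\nu$.

### 2.2. The Wirtinger inequality

**Proposition 2.3.** *Let $\phi$ be a self-dual four-form. There are an orthonormal basis $(\varepsilon_1,\dots,\varepsilon_8)$ of $\Sigma^+$ and numbers $\lambda_1\ge\dots\ge\lambda_8$ with sum zero such that:*

$$\phi=\frac1{16}\sum_i\lambda_i\Phi_{\varepsilon_i}\,,\qquad|\phi|^2=\frac1{16}\sum_i\lambda_i^2\,,\qquad\|\phi\|=\frac{\lambda_1+\lambda_2+\lambda_3+\lambda_4}8\,.$$

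*In particular, every Cayley form has comass one.*

*Proof.* The first two formulas follow by diagonalizing $A_\phi$ and applying Lemma 2.1.

Let $\xi$ be a unit decomposable four-form. Since $\xi\diamond\xi=1$, the endomorphism $A_\xi$ is a traceless symmetric involution. The set of these $A_\xi$ is invariant under conjugation by $\mathrm{Spin}(8)$.

The representation $\mathfrak{so}(8)\to\mathfrak{so}(\Sigma^+)$ is nonzero. It is therefore an isomorphism, by simplicity and dimension, so $\mathrm{Spin}(8)$ acts through all of $\mathrm{SO}(\Sigma^+)$. Consequently every traceless symmetric involution equals some $A_\xi$. Maximizing $\langle\phi,\xi\rangle=\frac1{16}\mathrm{Tr}(A_\phi A_\xi)$ gives:

$$\|\phi\|=\tfrac1{16}(\lambda_1+\dots+\lambda_4-\lambda_5-\dots-\lambda_8)\,,$$

which is the third formula. A Cayley form has eigenvalues $(14,-2,\dots,-2)$, and so it has comass one. ∎

**Theorem 2.4.** *Every four-form $\phi$ on $\mathbb R^8$ with $\|\phi\|\le1$ satisfies:*

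$$\ast(\phi\wedge\phi)\le14-\tfrac1{14}\,\mathrm{dist}(\phi,\mathcal Z)^2\,.$$

*Proof.* Assume first that $\phi$ is self-dual, and use Proposition 2.3. The cone of decreasing vectors with sum zero is generated by the vectors:

$$\lambda^{(j)}=\frac2{\min(j,8-j)}\,(\underbrace{8-j,\dots,8-j}_{j},\underbrace{-j,\dots,-j}_{8-j})\,,\qquad 1\le j\le7\,.$$

Let $\phi_j$ be the corresponding forms in the basis $(\varepsilon_i)$. Each has comass one, and the comass is linear on the cone. Hence $\phi=\sum_jw_j\phi_j$ with $w_j\ge0$ and $\sum_jw_j\le1$.

We have $\phi_1=\Phi_{\varepsilon_1}$, $\phi_7=-\Phi_{\varepsilon_8}$ and $\langle\phi_1,\phi_7\rangle=2$. Moreover:

$$(|\phi_1|^2,\dots,|\phi_7|^2)=(14,\ 6,\ \tfrac{10}3,\ 2,\ \tfrac{10}3,\ 6,\ 14)\,.$$

By the Cauchy–Schwarz inequality, $\langle\phi_i,\phi_j\rangle\le10$ unless $i=j\in\{1,7\}$. Setting $w=\max(w_1,w_7)$, we obtain:

$$|\phi|^2\le10+4(w_1^2+w_7^2)\le10+4w\,.$$

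The distance from $\phi$ to the corresponding form $\phi_1$ or $\phi_7$ is at most $2\sqrt{14}\,(1-w)$. Therefore:

$$\mathrm{dist}(\phi,\mathcal Z)^2\le56(1-w)\le14\,(14-|\phi|^2)\,.$$

This proves the self-dual case.

In general, split $\phi=\phi_++\phi_-$ into self-dual and anti-self-dual parts. The Hodge star preserves comass, so $\|\phi_+\|\le1$. The result follows from the identities $\ast(\phi\wedge\phi)=|\phi_+|^2-|\phi_-|^2$ and $\mathrm{dist}(\phi,\mathcal Z)^2=\mathrm{dist}(\phi_+,\mathcal Z)^2+|\phi_-|^2$. ∎

We also need two elementary bounds for the Euclidean norm.

**Lemma 2.5.** *Three-forms and four-forms on $\mathbb R^7$ satisfy $|\phi|^2\le7\|\phi\|^2$. Four-forms on $\mathbb R^8$ satisfy $|\phi|^2\le14\|\phi\|^2$.*

*Proof.* A two-form on $\mathbb R^6$ satisfies $|\beta|^2\le3\|\beta\|^2$, by its normal form. For a $k$-form we have $k|\phi|^2=\sum_i|\iota_{e_i}\phi|^2$. Each $\iota_{e_i}\phi$ is a form on $e_i^\perp$ of comass at most $\|\phi\|$. This gives the bound for three-forms on $\mathbb R^7$, and then the bound on $\mathbb R^8$. The Hodge star gives the remaining case. ∎

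## 3. Flat models and the realization theorem

In this section we transfer constant forms from flat tori to an arbitrary manifold. Throughout, $M$ is a closed, connected and oriented manifold of dimension $n\ge3$. We fix a tuple:

$$x=(x_1,\dots,x_r)\,,\qquad x_i\in H^{k_i}(M,\mathbb Q)\,,\qquad k_i\ge2\,.$$

The classes need not be linearly independent.

### 3.1. The Wirtinger body

Let $\mathcal I$ be the set of multi-indices $I=(I_1,\dots,I_r)$ such that $\sum_iI_ik_i=n$ and $I_i\le1$ whenever $k_i$ is odd. We assume that $\mathcal I$ is nonempty. Define $c(x)\in\mathbb Q^{\mathcal I}$ by:

$$c(x)_I=\int_Mx_1^{I_1}\cdots x_r^{I_r}\,.$$

For a tuple $\phi=(\phi_1,\dots,\phi_r)$ of constant forms on $\mathbb R^n$ with the same degrees, define $c(\phi)_I=\ast(\phi_1^{I_1}\wedge\dots\wedge\phi_r^{I_r})$.

**Definition 3.1.** The *Wirtinger body* $\mathcal B\subset\mathbb R^{\mathcal I}$ is the convex hull of the vectors $c(\phi)$ with $\|\phi_i\|\le1$ for all $i$. The *volume of $x$* is:

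$$\mathrm V(x)=\inf\{\mathrm{vol}(g)\ :\ \|x_i\|_g\le1\ \text{ for all } i\}\,.$$

**Lemma 3.2.** *The set $\mathcal B$ is the unit ball of a norm $|\cdot|_{\mathcal B}$ on $\mathbb R^{\mathcal I}$.*

*Proof.* It is compact and convex. It is symmetric because a reflection of $\mathbb R^n$ changes the sign of $c(\phi)$.

Given $I\in\mathcal I$, divide the coordinates into blocks, assigning $I_i$ blocks of size $k_i$ to the index $i$. Let $\phi_i$ be a small multiple of the sum of the volume forms of its blocks. Then $c(\phi)$ is a nonzero multiple of the $I$-th basis vector. Hence $\mathcal B$ has nonempty interior. ∎

**Lemma 3.3.** *Let $t>|c(x)|_{\mathcal B}$. There is a finite disjoint union $(T,g_T)$ of oriented flat $n$-tori with $\mathrm{vol}(g_T)<t$, carrying parallel forms $\phi_1,\dots,\phi_r$ such that:*

1. *each $\phi_i$ has degree $k_i$, rational periods and comass at most one;*
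2. *$\int_T\phi_1^{I_1}\wedge\dots\wedge\phi_r^{I_r}=c(x)_I$ for every $I\in\mathcal I$.*

*Proof.* Choose a rational number $t'$ with $|c(x)|_{\mathcal B}<t'<t$. Then $c(x)/t'$ is an interior point of $\mathcal B$.

Tuples with rational coefficients are dense among those of comass at most one. Hence $c(x)/t'$ lies in the convex hull of finitely many vectors $c(\phi^{a})$, where each $\phi^a$ is a rational tuple of comass at most one. All these vectors are rational, so the convex combination can be chosen rational. We obtain:

$$c(x)=\sum_at_a\,c(\phi^a)\,,\qquad t_a\in\mathbb Q_{>0}\,,\qquad\sum_at_a=t'\,.$$

Take the tori $\mathbb R^n/(t_a\mathbb Z\times\mathbb Z^{n-1})$, equipped with the forms $\phi^a$. ∎

### 3.2. Compression onto a flat model

Fix $(T,g_T,\phi)$ as in Lemma 3.3. The next proposition produces a map that covers $T$ exactly once and loses a dimension everywhere else.

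**Proposition 3.4.** *There exist:*

- *a finite simplicial complex $Y=T\cup A'$, where $T$ is affinely triangulated and $A'$ is a subcomplex of dimension $n-1$ containing the $(n-1)$-skeleton of $T$;*
- *classes $y_i\in H^{k_i}(Y,\mathbb Q)$ with $y_i|_T=[\phi_i]$;*
- *a Lipschitz map $F\colon M\to Y$ with $F^*y_i=x_i$.*

*Furthermore, if $\Delta_1,\dots,\Delta_N$ are the $n$-simplices of $T$, there are disjoint simplices $D_1,\dots,D_N$ in a coordinate ball of $M$ with the following property. The map $F$ sends each $D_m$ affinely onto $\Delta_m$, and sends $M'=M\setminus\bigcup_m\mathrm{int}\,D_m$ into $A'$.*

*Proof.* Consider the simply connected space $K=\prod_iK(\mathbb Q,k_i)$. Its reduced integral homology groups are rational vector spaces. Its rational cohomology is the free graded-commutative algebra on the tautological classes $\iota_1,\dots,\iota_r$ [10].

The tuples $x$ and $[\phi]$ define maps $f\colon M\to K$ and $j\colon T\to K$. By Lemma 3.3, every monomial of degree $n$ in the $\iota_i$ takes the same value on $f_*[M]$ and on $j_*[T]$. Therefore:

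$$f_*[M]=j_*[T]\quad\text{in }H_n(K,\mathbb Z)\,.\tag{3.1}$$

Using simplicial approximation and a simplicial mapping cylinder, we may assume that $K$ is a simplicial complex and that $j$ is the inclusion of an affine triangulation of $T$.

Let $A$ be the $(n-1)$-skeleton of $K$. Since $n\ge3$, it is simply connected, and the pair $(K,A)$ is $(n-1)$-connected. By the relative Hurewicz theorem [15, Theorem 4.32], two maps $(D^n,\partial D^n)\to(K,A)$ are homotopic as maps of pairs whenever they define the same class in $H_n(K,A)$.

Choose a closed oriented coordinate ball $D\subset M$. The manifold $M\setminus\mathrm{int}\,D$ has the homotopy type of a complex of dimension at most $n-1$. After a homotopy we may therefore assume that $f$ maps it into $A$. Then $f|_D$ represents the image of $f_*[M]$ in $H_n(K,A)$.

We construct a second map $u\colon(D,\partial D)\to(K,A)$. Choose $N$ disjoint Euclidean simplices in the interior of $D$, and map them onto $\Delta_1,\dots,\Delta_N$ by orientation-preserving affine isomorphisms. The complement of their interiors retracts onto the union of their boundaries with a tree of arcs. Since $A$ is path-connected, the map extends to this complement with values in $A$. The class of $u$ is $\sum_m[\Delta_m]$, which is the image of $j_*[T]$.

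By (3.1), the maps $f|_D$ and $u$ are homotopic as maps of pairs. Hence $f$ is homotopic to a map $F$ of the following form:

- outside $D$, it equals $f$;
- on a collar of $\partial D$ in $D$, it follows the boundary homotopy, which takes values in $A$;
- on the remaining concentric ball, it is a rescaled copy of $u$.

This defines the simplices $D_m$. By compactness, $F(M')$ lies in a finite subcomplex $A'\subset A$, which we enlarge to contain the $(n-1)$-skeleton of $T$. Set $Y=T\cup A'$ and $y_i=\iota_i|_Y$.

It remains to make $F$ Lipschitz. Embed $Y$ piecewise linearly in a Euclidean space. Approximate $F$ uniformly by a Lipschitz map that agrees with it on the $D_m$. On $M'$, compose this map with a Lipschitz neighbourhood retraction onto the polyhedron $A'$. For a sufficiently close approximation, the result is homotopic to $F$ and has all the required properties. ∎

### 3.3. From the flat model to smooth metrics

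**Proposition 3.5.** *For every $\epsilon>0$ there are a smooth metric $g$ on $M$ and smooth closed forms $\omega_i\in x_i$ such that $\|\omega_i\|\le1$ everywhere and $\mathrm{vol}(g)<\mathrm{vol}(g_T)+\epsilon$.*

*Proof.* We use the notation of Proposition 3.4 and proceed in three steps.

*Step 1: a smooth target.* Embed $Y$ piecewise linearly in $\mathbb R^p$ with $p>2n$. Let $U$ be an open neighbourhood that retracts onto $Y$, and extend the classes $y_i$ to $U$ by the retraction.

By Whitney's theorem, the inclusion of $T$ is uniformly close to a smooth embedding $j'\colon T\to U$. Extend the difference between $j'$ and the inclusion to a uniformly small Lipschitz map on $Y$. We obtain a Lipschitz map $e\colon Y\to U$, homotopic to the inclusion, with $e|_T=j'$.

The map $G=e\circ F$ is Lipschitz and satisfies $G^*y_i=x_i$. The set $G(M')\subset e(A')$ has zero $n$-dimensional Hausdorff measure. By the area formula:

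$$\mathrm{rank}\,dG<n\quad\text{almost everywhere on }M'\,.\tag{3.2}$$

*Step 2: forms and a semidefinite metric on the target.* Let $\varpi\colon U_1\to T$ be the projection of a tubular neighbourhood of $j'(T)$ in $U$. Choose smooth closed forms $\Omega_i$ on $U$ representing $y_i$.

On $U_1$ the difference $\Omega_i-\varpi^*\phi_i$ is exact. After subtracting the differential of a cut-off primitive, we may assume that $\Omega_i=\varpi^*\phi_i$ on a smaller neighbourhood $U_2\Subset U_1$ of $j'(T)$.

Choose smooth functions $\zeta_1,\zeta_2\ge0$ on $U$ as follows. The function $\zeta_1$ has compact support in $U_1$ and equals one on $U_2$. The function $\zeta_2$ vanishes on $j'(T)$ and equals one outside $U_2$. Writing $g_E$ for the Euclidean metric, define:

$$\hat g=\zeta_1\,\varpi^*g_T+\Lambda\,\zeta_2\,g_E\,.$$

This is a positive semidefinite tensor with $j'^*\hat g=g_T$.

Fix a neighbourhood $U_0\Subset U$ of $G(M)$. If the constant $\Lambda$ is large enough, then at every point of $U_0$:

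$$|\Omega_i(v_1,\dots,v_{k_i})|^2\le\det\big(\hat g(v_a,v_b)\big)\quad\text{for all }v_1,\dots,v_{k_i}\,.\tag{3.3}$$

Indeed, on $U_2$ this follows from $\hat g\ge\varpi^*g_T$ and $\|\phi_i\|\le1$. On $U_0\setminus U_2$ it follows from $\hat g\ge\Lambda g_E$ and the boundedness of $\Omega_i$.

*Step 3: smoothing.* Mollifying $G$ in charts gives smooth maps $G_l\colon M\to U_0$ that converge uniformly to $G$. Their differentials are uniformly bounded and converge to $dG$ almost everywhere. For large $l$, the map $G_l$ is homotopic to $G$ in $U$.

Fix any metric $g_0$ on $M$ and set:

$$g_l=G_l^*\hat g+l^{-1}g_0\,,\qquad\omega_{i,l}=G_l^*\Omega_i\,.$$

Then $g_l$ is a smooth Riemannian metric. The form $\omega_{i,l}$ represents $x_i$, and by (3.3) its comass with respect to $g_l$ is at most one. Dominated convergence and (3.2) give:

$$\lim_{l\to\infty}\mathrm{vol}(g_l)=\int_M\sqrt{\det G^*\hat g}=\sum_m\int_{D_m}\sqrt{\det F^*g_T}=\sum_m\mathrm{vol}(\Delta_m)=\mathrm{vol}(g_T)\,.$$

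Any sufficiently large $l$ has the required properties. ∎

We can now state the realization theorem.

**Theorem 3.6.** *Let $M$ be a closed, connected and oriented manifold of dimension $n\ge3$. Let $x$ be a tuple of rational cohomology classes of degree at least two, with $\mathcal I\neq\emptyset$. Then:*

$$\mathrm V(x)=|c(x)|_{\mathcal B}\,.$$

*Proof.* Lemma 3.3 and Proposition 3.5 give $\mathrm V(x)\le|c(x)|_{\mathcal B}$.

Conversely, suppose that $\|x_i\|_g\le1$ for all $i$, and fix $s>1$. Choose representatives $\omega_i$ with $\|\omega_i\|\le s^{k_i}$. Computing in oriented orthonormal frames, we have $c(\omega)\in s^n\mathcal B$ at every point. Integration gives $c(x)\in s^n\,\mathrm{vol}(g)\,\mathcal B$. Letting $s\to1$ proves the reverse inequality. ∎

**Remark 3.7.** The hypothesis $k_i\ge2$ makes $K$ simply connected, which is what the Hurewicz argument requires. We make no claim about classes of degree one.

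## 4. Optimal stable systolic inequalities

We now apply Theorem 3.6, taking squares of spinors as the constant forms. We begin with manifolds that have a single class in the relevant degree.

### 4.1. Betti number one

Define the *Wirtinger constant*:

$$W_{k,m}=\max\{|\phi^m|\ :\ \phi\in\wedge^k(\mathbb R^{km})^*,\ \|\phi\|\le1\}\,.$$

**Proposition 4.1.** *Let $M$ be closed, connected and oriented, of dimension $km$ with $k,m\ge2$. Suppose that $b_k(M)=1$, and that a generator $x$ of $H^k(M,\mathbb Z)/\mathrm{torsion}$ satisfies $d=|\int_Mx^m|\ne0$. Then $\mathrm{SR}_k(M)=W_{k,m}/d$.*

*Proof.* Since $b_k=1$, we have $\mathrm{stsys}_k(g)=\|x\|_g^{-1}$. By rescaling the metric, $\mathrm{SR}_k(M)=\mathrm V(x)^{-1}$. Here $\mathcal B=[-W_{k,m},W_{k,m}]$, so Theorem 3.6 gives $\mathrm V(x)=d/W_{k,m}$. ∎

**Theorem 4.2.** *Let $M$ be a closed, connected and orientable eight-manifold with $b_4(M)=1$. Orient it so that a generator $x$ of $H^4(M,\mathbb Z)/\mathrm{torsion}$ satisfies $\int_Mx^2=1$. Then:*

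1. *$\mathrm{SR}_4(M)=14$.*
2. *If $\mathrm{stsys}_4(g)=1$ and $\mathrm{vol}(g)^{-1}=14(1-\delta)$, then $x$ has a closed $L^\infty$ representative $\omega$ with:*
$$\frac1{\mathrm{vol}(g)}\int_M\mathrm{dist}(\omega,\mathcal Z)^2\le196\,\delta\,.$$
3. *A metric attains the supremum if and only if it admits a parallel Cayley form.*

*Proof.* The orientation exists by Poincaré duality. Theorem 2.4, applied with both orientations of $\mathbb R^8$, gives $W_{4,2}\le14$. Equation (2.2) and Proposition 2.3 show that a Cayley form attains this bound. Proposition 4.1 now proves (1).

For (2), note that $\|x\|_g=1$. Let $\omega$ be a weak $L^2$ limit of smooth representatives whose maximal comass tends to one. It is closed, represents $x$, and has comass at most one almost everywhere. By the Hodge decomposition, $\int_M\omega\wedge\omega=1$. Integrating Theorem 2.4 gives:

$$1\le14\,\mathrm{vol}(g)-\frac1{14}\int_M\mathrm{dist}(\omega,\mathcal Z)^2\,,$$

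which is the stated estimate.

For (3), suppose that $\delta=0$. Then $\omega$ takes values in $\mathcal Z$ almost everywhere. It is closed and self-dual, so it is harmonic and smooth. The forms $\Phi_\varepsilon$ and $-\Phi_{\varepsilon'}$ have different spectra on $\Sigma^+$. By connectedness, one of $\pm\omega$ is therefore a Cayley form at every point. A closed Cayley form is parallel, by a theorem of Fernández [12].

Conversely, let $\Phi$ be a parallel Cayley form and write $[\Phi]=ax$. Then $a^2=14\,\mathrm{vol}(g)$ and $\|x\|_g\le|a|^{-1}$. Hence $\mathrm{stsys}_4(g)^2\ge14\,\mathrm{vol}(g)$. ∎

**Corollary 4.3.** *Every Riemannian metric on $\mathbb{HP}^2$ satisfies:*

$$\mathrm{stsys}_4(g)^2<14\,\mathrm{vol}(g)\,,$$

*and the constant 14 is optimal. Likewise, $\mathrm{SR}_4(\mathbb{CP}^4)=14$.*

*Proof.* Only the strictness remains to be proved. A parallel Cayley form gives a parallel chiral spinor $\varepsilon$, so the metric is Ricci-flat. By the Lichnerowicz formula, every harmonic spinor is then parallel [19].

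Clifford multiplication on $\varepsilon$ is a parallel isomorphism from $T^*M$ onto the spinor bundle of opposite chirality. Since $b_1=0$, that bundle has no nonzero parallel sections. The index of the Dirac operator is thus nonzero. This is impossible on $\mathbb{HP}^2$, whose symmetric metric has positive scalar curvature. ∎

**Remark 4.4.** Proposition 4.1 also gives $\mathrm{SR}_4(\mathbb{HP}^m)=W_{4,m}$ for all $m\ge2$, and $\mathrm{SR}_8(\mathbb{OP}^2)=W_{8,2}$. Züst [22] constructed a form $\Phi\in\wedge^8(\mathbb R^{16})^*$ of comass one with $|\Phi\wedge\Phi|=294$. Consequently $\mathrm{SR}_8(\mathbb{OP}^2)\ge294$. We do not evaluate $W_{8,2}$, or $W_{4,m}$ for $m\ge3$. What remains of these systolic problems is finite-dimensional linear algebra.

### 4.2. General eight-manifolds

Let $M$ be a closed, connected and oriented eight-manifold with $b_4\ge1$. Let $Q$ be the intersection form on $L=H^4(M,\mathbb Z)/\mathrm{torsion}$. Poincaré duality identifies $L$ with integral homology modulo torsion, so that $x(v)=Q(x,v)$.

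A *majorant* of $Q$ is a positive definite form $Q_J=Q(\cdot,J\cdot)$, where $J$ is a $Q$-orthogonal involution of $L\otimes\mathbb R$. We set:

$$\mu(Q)=\sup_J\ \min_{v\in L\setminus\{0\}}Q_J(v,v)\,.$$

The analogous invariant governs the conformal systoles of four-manifolds [16].

Let $\mathcal C_r$ be the convex hull of the matrices $(a_ib_j)$ with $a,b\in\{\pm1\}^r$. Grothendieck's inequality states that $(\langle u_i,w_j\rangle)\in K_G\,\mathcal C_r$ whenever the $u_i$ and $w_j$ lie in the unit ball of a real Hilbert space. The universal constant satisfies $K_G<1.783$ [18].

**Theorem 4.5.** *We have:*

$$\frac{14}{K_G}\,\mu(Q)\le\mathrm{SR}_4(M)\le14\,\mu(Q)\,.$$

*If $Q$ is an orthogonal sum of copies of $\langle1\rangle$, $\langle-1\rangle$ and the hyperbolic plane, then also $\mathrm{SR}_4(M)\ge14$.*

*Proof.* Given $g$, let $J$ be the Hodge star on harmonic four-forms. Harmonic forms minimize the $L^2$ norm in their class, so Lemma 2.5 gives:

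$$Q_J(x,x)\le14\,\mathrm{vol}(g)\,\|x\|_g^2\,.$$

By the Cauchy–Schwarz inequality, $\|v\|_g^2\le14\,\mathrm{vol}(g)\,Q_J(v,v)$ for every $v$. This proves the upper bound.

For the lower bounds, consider a tuple of $r$ rational classes of degree four. Then $c(x)$ is the symmetric matrix $(Q(x_i,x_j))$.

Let $\Phi_+$ be a Cayley form, and let $\Phi_-$ be its pull-back by a reflection. Then $\Phi_\pm\wedge\Phi_\pm=\pm14\,\nu$ and $\Phi_+\wedge\Phi_-=0$. Given $a,b\in\{\pm1\}^r$, define:

$$\phi_i=\frac{a_i+b_i}2\,\Phi_++\frac{a_i-b_i}2\,\Phi_-\,.$$

Each $\phi_i$ has comass one, and $\ast(\phi_i\wedge\phi_j)=7(a_ib_j+b_ia_j)$. Hence $\mathcal B$ contains every symmetric matrix in $14\,\mathcal C_r$. By Theorem 3.6:

$$c(x)\in s\,\mathcal C_r\quad\Longrightarrow\quad\mathrm V(x)\le s/14\,.\tag{4.1}$$

Fix a majorant $Q_J$ and $\epsilon>0$. Choose finitely many rational classes $x_i$ in the unit ball of $Q_J$ such that:

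$$\max_i|Q(x_i,v)|\ge(1-\epsilon)\,Q_J(v,v)^{1/2}\quad\text{for all }v\,.$$

This is possible because $Q(x,v)=Q_J(x,Jv)$ and $J$ is an isometry of $Q_J$. The same identity and Grothendieck's inequality give $c(x)\in K_G\,\mathcal C_r$.

By (4.1), there is a metric of volume less than $K_G/14+\epsilon$ with $\|x_i\|_g\le1$ for all $i$. For this metric, $\|v\|_g\ge(1-\epsilon)Q_J(v,v)^{1/2}$ for every $v$. Letting $\epsilon\to0$ and taking the supremum over $J$ proves the first lower bound.

For the last statement, choose a basis $(x_i)$ of $L$ whose Gram matrix $P$ is a signed permutation matrix. Then $P$ is the average of $(Pa)a^{t}$ over $a\in\{\pm1\}^r$, so $P\in\mathcal C_r$. By (4.1), $\mathrm V(x)\le1/14$. Every nonzero $v\in L$ has a nonzero integer pairing with some $x_i$. Hence $\mathrm{stsys}_4(g)\ge1$ whenever $\|x_i\|_g\le1$ for all $i$. ∎

**Corollary 4.6.** *We have $\mathrm{SR}_4(S^4\times S^4)=14$, and $\mathrm{SR}_4(\#_b\,\mathbb{HP}^2)=14$ for every $b\ge1$. The ratio $\mathrm{SR}_4(\#_b(S^4\times S^4))$ lies between two positive constant multiples of $b$.*

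*Proof.* The majorants of the hyperbolic plane are the forms $tp^2+t^{-1}q^2$ with $t>0$. The only majorant of $\langle1\rangle^{\oplus b}$ is the form itself. In both cases $\mu(Q)=1$, and Theorem 4.5 applies.

For a sum of $b$ hyperbolic planes, every majorant has determinant one. Minkowski's theorem therefore gives $\mu(Q)=O(b)$. On the other hand, $R\oplus R^{-1}$ is a majorant for every positive definite matrix $R$ of size $b$. By the Conway–Thompson theorem [20, Chapter II], there are unimodular integral $R$ whose minimum is at least a fixed positive multiple of $b$. The form $R^{-1}$ is then isomorphic to $R$. Theorem 4.5 completes the proof. ∎

### 4.3. Lower dimensions

Restricting the square of a spinor to a hyperplane gives the optimal constant in dimension seven.

**Corollary 4.7.** *Let $M$ be a closed, connected and oriented seven-manifold with $b_3(M)=1$, for instance $S^3\times S^4$. Then:*

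$$\sup_g\frac{\mathrm{stsys}_3(g)\,\mathrm{stsys}_4(g)}{\mathrm{vol}(g)}=7\,.$$

*Proof.* Choose generators $x_1$ and $x_2$ in degrees three and four with $\int_Mx_1x_2=1$. The two systoles are $\|x_1\|_g^{-1}$ and $\|x_2\|_g^{-1}$. Lemma 2.5 gives $1\le7\,\|x_1\|_g\|x_2\|_g\,\mathrm{vol}(g)$, which is the upper bound.

Write a Cayley form as $\Phi=e^8\wedge\varphi+\psi$, with $\varphi$ and $\psi$ forms on $\mathbb R^7$. Both have comass at most one, and (2.2) gives $|\varphi\wedge\psi|=7$. Hence $\mathcal B=[-7,7]$, and Theorem 3.6 yields $\mathrm V(x_1,x_2)=1/7$. ∎

**Remark 4.8.** The proof of Theorem 4.5 applies unchanged to the stable two-systole of a four-manifold, with 14 replaced by 2. One uses the bound $|\phi|^2\le2\|\phi\|^2$ for two-forms on $\mathbb R^4$, and takes $\Phi_\pm$ to be Kähler forms of opposite orientations. In particular, $\mathrm{SR}_2(S^2\times S^2)=2$.
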